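\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\Ap}{{\mathcal A}_{\rm prin}}
\newcommand{\DT}{{\rm DT}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\vt}{\vartheta}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Rationality of Donaldson--Thomas transformations\\ and Duality Conjectures for cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
A quiver determines a cluster variety, a formal Donaldson--Thomas transformation of it, and a formal canonical basis of theta functions. Goncharov and Shen conjectured that the transformation is rational exactly when the basis consists of regular functions.

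We prove this for every quiver, for the DT-transformation defined by the cluster scattering diagram. In fact there is a dichotomy. Either this transformation is an automorphism of the algebra of regular functions and the full Fock--Goncharov conjecture holds, or the transformation is transcendental.

For the DT-transformation defined by a potential, we prove that rationality implies the full Fock--Goncharov conjecture. The converse fails, even for a very general potential on a quiver with three vertices.
\end{abstract}

\section{Introduction}

\subsection{Summary}

Let $Q$ be a quiver without loops or 2-cycles. It defines a cluster Poisson variety $\cX$ and a cluster variety with principal coefficients $\Ap$. Duality Conjectures \cite{FG} predict canonical bases in their algebras of regular functions. Gross, Hacking, Keel and Kontsevich \cite{GHKK} constructed the candidates, called \emph{theta functions}. In general these are infinite series. One says that the \emph{full Fock--Goncharov conjecture} holds if they are all regular and form a basis.

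Kontsevich and Soibelman \cite{KS} encoded the Donaldson--Thomas invariants of $Q$, equipped with a potential, in a formal transformation of $\cX$. Goncharov and Shen \cite{GS} computed it for moduli spaces of ${\rm PGL}_m$-local systems on admissible surfaces. There it is a cluster transformation, and they deduced the existence of canonical bases. For an arbitrary quiver they conjectured \cite[Conjecture 1.16]{GS}:
\[
\mbox{the DT-transformation is rational}\quad\Longleftrightarrow\quad\mbox{the canonical basis is regular}.
\]

Two transformations can be meant here. One, denoted $\DT^W$, counts modules over the Jacobian algebra of a potential $W$. The other, denoted $\DT$, sends each initial cluster variable to the theta function with the opposite tropical coordinates. We call it the \emph{canonical DT-transformation}. It is the one singled out by \cite[Conjecture 1.14]{GS}. The two agree if $Q$ has a cluster DT-transformation and $W$ is non-degenerate \cite{Mou}, but not always \cite{CMQ}. We decide the conjecture for both.

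\begin{theorem}\label{A}
For any quiver the following conditions are equivalent.
\begin{itemize}
\item[a)] The transformation $\DT$ of $\cX$ is algebraic.
\item[b)] The transformation $\DT$ of $\cX$ is rational.
\item[c)] All theta functions on $\cX$ are regular.
\item[d)] All theta functions on $\Ap$ are regular.
\end{itemize}
If they hold, the theta functions form bases of $\cO(\cX)$ and $\cO(\Ap)$, and $\DT$ is an automorphism of both algebras.
\end{theorem}

The last sentence gives \cite[Conjecture 1.18]{GS} for $\DT$ on $\cX$ and $\Ap$. That conjecture describes the span of the canonical basis as the space of functions which stay regular under all powers of $\DT$.

\begin{theorem}\label{B}
If the transformation $\DT^W$ of $\cX$ is rational for some potential $W$, then the conditions of Theorem \ref{A} hold.
\end{theorem}

Here $W$ need not be generic or non-degenerate. For example, Theorem \ref{B} applies if some Jacobian algebra of $Q$ is finite dimensional.

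\begin{theorem}\label{C}
Let $Q$ be the oriented triangle with arrows of multiplicities $2,4,4$. It satisfies the conditions of Theorem \ref{A}. However, for a very general potential $W$ the transformation $\DT^W$ of $\cX$ is not algebraic.
\end{theorem}

Throughout we work in the classical limit, with skew-symmetric forms, and we count modules by ordinary Euler characteristics, as in \cite{N,Br}. We make no claims about quantum DT-transformations.

\subsection{Definitions}

\paragraph{Cluster varieties.}
Let $I$ be the set of vertices of $Q$. Let $N$ be the lattice with basis $\{e_i\}_{i\in I}$, and $M$ the dual lattice, with the dual basis $\{f_i\}$. Denote by $N^+$ the set of non-zero vectors in $N$ with non-negative coordinates. The \emph{degree} $|n|$ is the sum of the coordinates of $n$. Set
\[
(e_i,e_j)=\#\{j\to i\}-\#\{i\to j\},\qquad p(n)=(n,\cdot)\in M,\qquad K=\ker p,\qquad V=p(N_\R).
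\]
The sign is opposite to the one in \cite{GS}, which amounts to reversing the arrows. The lattice $L=M\oplus N$ has the symplectic form
\[
\om(m+n,m'+n')=\la m,n'\ra-\la m',n\ra+(n,n').
\]
For $\mu=m+n$ put $\bar\mu=m+p(n)\in M$, so that $\om(\mu,n')=\la\bar\mu,n'\ra$. The algebra $\C[L]$ has the Poisson bracket $\{z^\mu,z^\nu\}=\om(\mu,\nu)z^{\mu+\nu}$. The cluster variables, the Poisson coordinates and the coefficients are
\[
x_i=z^{f_i},\qquad X_i=z^{e_i},\qquad y_i=z^{e_i-p(e_i)}.
\]
For a primitive $n\in N$ and an integer $c\geq0$ set
\[
E_{n,c}(z^\mu)=z^\mu(1+z^n)^{c\,\om(n,\mu)},\qquad \cO(n,c)=\C[L]\cap E_{n,c}(\C[L]).
\]
Then $\cO(n,c)$ is a Poisson subalgebra. A Laurent polynomial lies in it if and only if its part supported on any line $\mu+\Z n$ with $k=\om(n,\mu)>0$ is divisible by $(1+z^n)^{ck}$. By \cite[Corollary 1.7]{BFZ},
\[
U:=\cO(\Ap)=\bigcap_{i\in I}\cO(e_i,1),\qquad \cO(\cX)=U\cap\C[N].
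\]
The algebra $U$ is graded by $L/N$.

\paragraph{DT-transformations.}
The theta functions, recalled in Section \ref{s2}, have the form
\[
\vt_\mu=z^\mu F_{\bar\mu}(X),\qquad \mu\in L,
\]
where $F_m$ is a power series with constant term $1$ and non-negative integer coefficients. Those with $\mu\in N$ are the theta functions on $\cX$. Put
\[
\Theta=\{m\in M~|~F_m\mbox{ is a polynomial}\}.
\]
With $F_i:=F_{-f_i}$, the canonical DT-transformation is
\begin{equation}\label{DT}
x_i\longmapsto x_i^{-1}F_i,\qquad y_i\longmapsto y_i^{-1},\qquad X_j\longmapsto X_j^{-1}\prod_iF_i^{(e_j,e_i)}.
\end{equation}

Let $W$ be a formal potential over $\C$. Let $P_i$ be the projective module over the completed Jacobian algebra given by the paths starting at $i$. The transformation $\DT^W$ is defined by (\ref{DT}), with $F_i$ replaced by
\[
F_i^W=\sum_n\chi({\rm Quot}_n(P_i))\,z^n.
\]
Here ${\rm Quot}_n$ parametrizes nilpotent quotient modules of dimension vector $n$. Either transformation of $\cX$ is called \emph{rational}, respectively \emph{algebraic}, if the images of all $X_j$ are rational, respectively algebraic over $\C(X)$.

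\paragraph{Example.}
Let $Q$ be the oriented triangle with all multiplicities equal to $k\geq3$. For $k=3$ this is the quiver of the local projective plane. Suppose that $F=F_1F_2F_3$ is a polynomial, and let $h_j$ be the maximum of $(e_j,\cdot)$ on its support. The inequalities $(e_j,\cdot)\leq h_j$ define a triangle in $N_\R/K_\R$ with sides $se_1,se_2,se_3$, where $ks=h_1+h_2+h_3$. Since $F/(x_1x_2x_3)\in U$, we have $s\geq1+h_j$. So $3s\geq3+ks$, which is impossible. Therefore $\DT$ is transcendental, and no potential makes $\DT^W$ rational.

For $W=0$ the series $F_i^W$ are algebraic, since $F^W_i=1+X_i\prod_{i\to j}F^W_j$. So ``rational'' cannot be replaced by ``algebraic'' in Theorem \ref{B}.

\subsection{Earlier work and the scheme of the proof}

The full Fock--Goncharov conjecture is known when there is a cluster DT-transformation \cite[Theorem 1.17]{GS}, and more generally when the cluster complex lies in no half-space \cite{GHKK}. It fails in general \cite{GHK}. Cluster varieties whose form has rank two were classified by Mandel \cite{Ma}. Zhou \cite{Z} computed the canonical DT-transformation of the Markov quiver, which is rational but not cluster. For recent work on $\DT^W$ and its comparison with $\DT$ see \cite{F}.

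Cheung, Magee, Mandel and Muller \cite{CMMM} proved the reciprocity of tropical theta functions, assuming that both sides are finite. Finiteness is exactly what we need to decide. So we prove a one-sided form of reciprocity without this assumption, in Lemma \ref{rec}.

The proof of Theorem \ref{A} has three steps.
\begin{enumerate}
\item The regular theta functions span $U$, and $\Theta$ is the set of integral directions in which the series defining $\DT^{-1}$ are bounded (Section \ref{s3}). The tool is the convexity of tropicalized regular functions along broken lines, conjectured in \cite[Section 8]{GHKK}. We obtain it by induction along the attractor flow of \cite{KS2}.
\item The cone $\Theta$ has no rational facet (Section \ref{s4}).
\item If $\DT$ is algebraic and $\Theta\neq M$, Puiseux expansions produce such a facet (Section \ref{s5}).
\end{enumerate}
Theorems \ref{B} and \ref{C} are proved in Sections \ref{s6} and \ref{s7}.

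\section{Scattering diagrams and theta functions}\label{s2}

\paragraph{The cluster scattering diagram \cite[Theorems 1.12, 1.13]{GHKK}.}
A \emph{wall} is a rational polyhedral cone of full dimension in a hyperplane $n^\perp=\{u\in L_\R~|~\om(u,n)=0\}$, where $n\in N^+$ is primitive, together with a function $f\in1+z^n\Z_{\geq0}[[z^n]]$. Crossing it from the side $\om(\cdot,n)<0$ acts by the Poisson automorphism
\[
z^\mu\longmapsto z^\mu f^{\om(n,\mu)}.
\]
The cluster scattering diagram is a collection of walls, pulled back by the map $u\mapsto\bar u$, with the following properties.
\begin{itemize}
\item Modulo terms of any given degree, only finitely many walls are non-trivial.
\item The \emph{transport} along a path, that is the composition of the wall-crossings, depends only on the endpoints.
\item The only walls containing their vector $n$ are $(e_i^\perp,1+X_i)$.
\end{itemize}

Put $N_u=\{n\in N~|~\om(u,n)=0\}$. We call $u$ \emph{generic} if $N_u=0$. If $N_u=\Z n$, we denote by $f_u$ the product of the functions of the walls containing $u$. No walls meet the chambers $C^\pm=\{u~|~\pm\om(u,e_i)>0\mbox{ for all }i\}$. Let $\p$ be the transport from $C^-$ to $C^+$.

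\paragraph{Broken lines \cite[Section 3]{GHKK}.}
We parametrize them backwards. A broken line with initial exponent $\mu\in L$ and generic endpoint $u$ is a piecewise linear path $\gamma:[0,\infty)\to L_\R$ with finitely many breaks, such that $\gamma(0)=u$ and $\gamma'(\tau)=\mu$ for large $\tau$. At a break it crosses a wall in some $n^\perp$ transversally, and
\[
\gamma'(\tau-0)=\gamma'(\tau+0)+jn,\qquad\mbox{where $z^{jn}$ occurs in }f_{\gamma(\tau)}^{\,|\om(n,\gamma')|}.
\]
Since $u$ is generic, $N_{\gamma(\tau)}=\Z n$. The series $\vt_{\mu,u}$ is the sum of the monomials $z^{\gamma'(0)}$ over all such lines, taken with positive coefficients. We write $\vt_\mu$ for it if $u\in C^+$, and $\vt^-_\mu$ if $u\in C^-$. We use the following facts from \cite[Sections 3, 6, 7]{GHKK}.
\begin{itemize}
\item[T1)] The transport from $u$ to $u'$ takes $\vt_{\mu,u}$ to $\vt_{\mu,u'}$. One has $\vt_\mu=z^\mu$ for $\mu$ in the closure of $C^+$, and $\vt_\mu^-=z^\mu$ for $\mu$ in the closure of $C^-$.
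\item[T2)] A product $\vt_\mu\vt_\nu$ is a formal sum of theta functions. The coefficient of $\vt_\rho$ in it equals the coefficient of $z^\rho$ in $\vt_{\mu,u}\vt_{\nu,u}$, for generic $u$ close enough to $\rho$.
\item[T3)] If $\bar\mu\in\Theta$, then $\vt_\mu\in U$.
\end{itemize}
By T1), $\DT=\p\circ\Sigma$, where $\Sigma(z^\mu)=z^{-\mu}$. Define series $F_i^-$ and a convex cone $\Omega$ by
\[
\p^{-1}(x_i)=\vt^-_{f_i}=x_iF_i^-,\qquad
\Omega=\{v\in M_\R~|~v\mbox{ is bounded below on the support of each }F_i^-\}.
\]
The cone $\Omega$ contains all $f_i$.

\begin{lemma}\label{rec}
Let $g\in M$, and suppose that $\la g,\cdot\ra\geq-B_i$ on the support of $F_i^-$, for all $i$. Then $F_g$ is a polynomial of degree at most $B_i$ in $X_i$.
\end{lemma}

\begin{proof}
Let $z^n$ occur in $F_g$, and let $q=\sum q_if_i$ be generic, with all $q_i>0$. There is a broken line ending at $q$ of the form
\[
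\gamma(\tau)=q+\tau g+\sum_a\min(\tau,\tau_a)\,n_a,\qquad\sum_an_a=n.
\]
Keeping the vectors $n_a$, move $q$ to a nearby rational point. The times $\tau_a$ become rational, and the wall functions at the breaks do not change in degrees $\leq|n|$. Put $n^*=\sum\tau_an_a$. Adding the equations $\om(\gamma(\tau_a),n_a)=0$ and using skew-symmetry, we get
\begin{equation}\label{inv}
\la q,n\ra=-\la g,n^*\ra.
\end{equation}

Choose an integer $k>0$ making $kq$ and all $k\tau_a$ integral. Consider the path
\[
s\longmapsto ks\,\gamma(1/ks)=g+s\,kq+\sum_a\min(s,1/k\tau_a)\,k\tau_an_a.
\]
Its breaks lie on the same rays as those of $\gamma$. At the $a$-th break, both the bend and the absolute value of the pairing with the normal are multiplied by $k\tau_a$. If $z^{n_a}$ occurs in $f^\kappa$, then by positivity $z^{k\tau_an_a}$ occurs in $f^{k\tau_a\kappa}$. So, moving the endpoint to a generic point $u$ near $g$, we get a broken line. Hence $z^{kq+kn^*}$ occurs in $\vt_{kq,u}$.

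This series is the transport of $z^{kq}\prod(F_i^-)^{kq_i}$ along a segment from $C^-$ to $u$. The segment crosses only walls whose vectors $n'$ satisfy $\om(u,n')>0$. For $u$ close enough to $g$, those of degree $\leq|kn^*|$ satisfy $\la g,n'\ra\geq0$. Therefore $-\la g,n^*\ra\leq\sum q_iB_i$. By (\ref{inv}), $\la q,n\ra\leq\sum q_iB_i$ for a dense set of positive $q$. The lemma follows.
\end{proof}

\section{Regular functions and walls}\label{s3}

\begin{theorem}\label{basis}
The functions $\vt_\mu$ with $\bar\mu\in\Theta$ form a basis of $U$. Moreover, $\Theta=\Omega\cap M$.
\end{theorem}

For a non-zero Laurent polynomial $G$, let $\psi_G(u)$ be the maximum of $\om(u,\cdot)$ on its support. The \emph{top form} $G_u$ is the sum of the terms where this maximum is attained. Theorem \ref{basis} rests on the following statement.

\begin{proposition}\label{key}
Let $G\in U$ be non-zero and homogeneous. Let $N_u=\Z n$ with $n\in N^+$, so that $G_u$ is supported on a line $\mu+\Z n$. If $k=\om(n,\mu)>0$, then $f_u$ is a polynomial, and $f_u^k$ divides $G_u$.
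\end{proposition}

\subsection{Charts}

For $u\in L_\R$, let $R_u$ be the Poisson algebra of series $\sum a_\mu z^\mu$ having, for each $t$, only finitely many terms with $\om(u,\mu)>t$. A series is \emph{small} if $\om(u,\cdot)<0$ on its support. By the Baker--Campbell--Hausdorff formula, the automorphisms $\exp\{h,\cdot\}$ with small $h$ form a group ${\cal G}_u$. They do not change top forms.

Let $n\in N_u$ be primitive. An element of $R_u$ has finitely many terms on each line $\mu+\Z n$. So the divisibility conditions defining $\cO(n,c)$ define a closed Poisson subalgebra $\cO_u(n,c)\subset R_u$. We say that $G\in R_u$ is \emph{$(n,c)$-regular at $u$} if $\varphi(G)\in\cO_u(n,c)$ for some $\varphi\in{\cal G}_u$. We call such a $\varphi$ a \emph{chart}. For $\lambda\in L$, a chart $\exp\{h,\cdot\}$ is \emph{$\lambda$-positive} if $\om(\lambda,\cdot)>0$ on the support of $h$.

\begin{lemma}\label{chart}
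Let $G$ be $(n,c)$-regular at $u$.

i) If $\lambda=n$ or $\om(\lambda,n)\neq0$, then there is a $\lambda$-positive chart.

ii) If $G$ is a Laurent polynomial, then it is $(n,c)$-regular at $u-tn$ for all $t\geq0$.
\end{lemma}

\begin{proof}
i) Every monomial $z^\mu$ is a sum $h'+h''$ of polynomials supported on $\mu+\Z n$, where $h'\in\cO(n,c)$ and $\om(\lambda,\cdot)>0$ on the support of $h''$. Indeed, put $k=\om(n,\mu)$. If $k\leq0$, take $h''=0$. If $k>0$ and $\lambda=n$, take $h'=0$. In the remaining case use the fact that any $ck$ consecutive powers of $T$ span $\C[T^{\pm1}]/(1+T)^{ck}$.

Split the Hamiltonian $h$ of a chart $\varphi$ in this way. If $\om(u,\cdot)\leq-\varepsilon$ on the support of $h$, then
\[
\varphi=\exp\{h',\cdot\}\circ\exp\{h_1,\cdot\}\circ\exp\{h'',\cdot\},
\]
where $\om(u,\cdot)\leq-2\varepsilon$ on the support of $h_1$. Repeat this with $h_1$, and so on. In the limit we get a Birkhoff factorization $\varphi=\varphi'\varphi''$, where $\varphi'$ is an automorphism of $\cO_u(n,c)$ and $\varphi''$ is $\lambda$-positive. Then $\varphi''$ is a chart.

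ii) An $n$-positive chart $\varphi$ belongs to ${\cal G}_{u-tn}$ for all $t\geq0$, and the series $\varphi(G)$ does not depend on $t$.
\end{proof}

\subsection{Mutations of planar configurations}

Let $\Lambda\subset N$ be a saturated sublattice of rank two on which $\om\neq0$. A \emph{configuration} is a sequence of primitive vectors $\alpha_1,\dots,\alpha_r\in\Lambda$ with $\om(\alpha_i,\alpha_j)>0$ for $i<j$, together with series $g_j\in1+z^{\alpha_j}\C[[z^{\alpha_j}]]$. Let $E_j(z^\mu)=z^\mu g_j^{\om(\alpha_j,\mu)}$. The product $E_1\cdots E_r$ factors uniquely into automorphisms of the same kind, one for each primitive vector $n$ in the cone spanned by the $\alpha_j$, taken in the opposite order of slopes. This defines the \emph{outgoing function} at $n$. It equals $g_1$ for $n=\alpha_1$ and $g_r$ for $n=\alpha_r$. Outside the cone we set it equal to $1$.

Some of the vectors will be \emph{marked}. For these we require $g_j=(1+z^{\alpha_j})^{c_j}$ with $c_j\in\Z_{\geq0}$, and put
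\[
T_j(\mu)=\mu+c_j\,\om(\mu,\alpha_j)\alpha_j.
\]
If $\alpha_r$, respectively $\alpha_1$, is marked, define the \emph{left}, respectively \emph{right}, \emph{mutation} of the configuration as
\[
(-\alpha_r,\ T_r\alpha_1,\dots,T_r\alpha_{r-1}),\qquad\mbox{respectively}\qquad(T_1^{-1}\alpha_2,\dots,T_1^{-1}\alpha_r,\ -\alpha_1).
\]
Each vector keeps its marking and the coefficients of its series.

Left and right mutations are exchanged by the symmetry which changes the signs of $\om$, $u$, $n$ and all $\alpha_j$, and reverses the order of the $\alpha_j$. It preserves $R_u$ and $\cO_u(\alpha_j,c_j)$. It replaces $E_1\cdots E_r$ by its inverse conjugated by $\Sigma$, and so respects outgoing functions.

A possibly empty sequence of mutations, all left or all right, is said to \emph{resolve} $n$ if two conditions hold. Before each mutation, $n$ is interior to the cone. At the end, $n$ is either outside the cone or a marked extreme vector.

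\begin{lemma}\label{mut}
Let $N_u=\Lambda$. Let $G$ be a Laurent polynomial which is $(\alpha_j,c_j)$-regular at $u$ for each marked $\alpha_j$. Suppose that $n$ can be resolved. Then, for some $c\geq0$, the outgoing function at $n$ is $(1+z^n)^c$, and $G$ is $(n,c)$-regular at $u-tn$ for all $t>0$.
\end{lemma}

\begin{proof}
By symmetry we may use left mutations. Consider one of them. Put $\beta=\alpha_r$, $T=T_r$, $E=E_{\beta,c_r}$ and $E^-=E_{-\beta,c_r}$. Then
\begin{equation}\label{ET}
E^{-1}(z^\mu)=z^{T\mu}(1+z^{-\beta})^{c_r\om(\mu,\beta)}=E^-(z^{T\mu}).
\end{equation}

\emph{1. Outgoing functions.} For $j<r$, the Hamiltonian of $E_j$ is a series in $z^{\alpha_j}$, and $E^{-1}(z^{\alpha_j})$ is a polynomial supported on the segment $[\alpha_j,T\alpha_j]$. So $\Pi=E^{-1}E_1\cdots E_{r-1}E$ is supported in the intersection of the old and the new cones. The old product is $E\,\Pi$. By (\ref{ET}), the new one is $\Pi E^-$. Hence the outgoing functions away from $\pm\beta$ do not change.

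\emph{2. Divisibility.} Let $\alpha=\alpha_j$ be marked, $j<r$, and $c=c_j$. We need a variant of the invariance of upper bounds from \cite{BFZ}:
\begin{equation}\label{ub}
E^{-1}\bigl(\cO(\alpha,c)\cap\cO(\beta,c_r)\bigr)\subset\cO(T\alpha,c).
\end{equation}
Let $w$ be the valuation on $\C(L)$ with $w\bigl(z^\mu(1+z^{T\alpha})^l\bigr)=l-c\,\om(T\alpha,\mu)$, computed on Laurent polynomials as the minimum over lines parallel to $T\alpha$. Then $\cO(T\alpha,c)=\C[L]\cap\{w\geq0\}$. If $c=0$ there is nothing to prove. Otherwise $w(z^{-\beta})=c\,\om(\alpha,\beta)\geq1$. So (\ref{ET}) gives
\[
w(E^{-1}z^\mu)=-c\,\om(\alpha,\mu),\qquad w\bigl(E^{-1}(1+z^\alpha)\bigr)\geq1.
\]
Thus $w\geq0$ on $E^{-1}\cO(\alpha,c)$. Since $E^{-1}\cO(\beta,c_r)\subset\C[L]$, we get (\ref{ub}). It holds for the completed algebras too, because it can be applied to each coset of $\Lambda$ separately.

\emph{3. Regularity.} Let $G\in R_u$ be regular for all marked vectors. Since $n$ is interior, $\om(n,\beta)>0$. Choose an $n$-positive chart $\varphi$ for $\beta$, and put
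\[
G'=E^{-1}\varphi(G)\in\cO_u(-\beta,c_r).
\]
For a marked $\alpha_j\neq\beta$, the series $\varphi(G)$ has a $(-\beta)$-positive chart $\exp\{h,\cdot\}$ for $\alpha_j$. Then $h\in\cO_u(\beta,c_r)$, so this chart moves $\varphi(G)$ into $\cO_u(\alpha_j,c_j)\cap\cO_u(\beta,c_r)$. The series $E^{-1}h$ is small. By (\ref{ub}), $\exp\{E^{-1}h,\cdot\}$ is a chart for $G'$ and $(T\alpha_j,c_j)$. So $G'$ is regular for all marked vectors of the new configuration.

\emph{4. Conclusion.} Perform the whole sequence of mutations. If $n$ ends up outside the cone, take $c=0$. Otherwise it is marked, with some exponent $c$, and we apply one more $n$-positive chart. We have moved $G$ into $\cO_u(n,c)$ by $n$-positive charts and by maps $E^{-1}$ whose vectors satisfy $\om(n,\beta)>0$. All these maps belong to ${\cal G}_{u-tn}$ for $t>0$. The function $\om(n,\cdot)$ is bounded below on the support of every intermediate series, so the same computation is valid in $R_{u-tn}$.
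\end{proof}

\begin{lemma}\label{plane}
Let $\Phi\subset\Lambda_\R$ be a convex polygon, possibly degenerate, on which $\om(n,\cdot)>0$. Let $h_j$ be the maximum of $\om(\alpha_j,\cdot)$ on $\Phi$. Suppose that $\alpha_j$ is marked exactly when $h_j>0$, and that in this case the maximum is attained along a translate of the segment $[0,c_jh_j\alpha_j]$. Then $n$ can be resolved.
\end{lemma}

\begin{proof}
Orient the plane by $\om$, and measure angles from $n$. We may assume that $n$ is interior. So the angles $\phi_1<\dots<\phi_r$ of the vectors satisfy $\phi_1<0<\phi_r<\phi_1+\pi$. The polygon subtends an interval $[a,b]\subset(0,\pi)$. The vector $\alpha_j$ is marked if and only if $a-\pi<\phi_j<b$. Each $T_j$ turns rays counterclockwise. Lift it to an increasing homeomorphism of $\R$ fixing $\phi_j+\pi\Z$.

Traverse counterclockwise the part of $\partial\Phi$ facing away from the origin. The angle increases, and we meet the edges corresponding to the marked $\alpha_j$ in the order of $j$. The $j$-th edge runs from a point $\mu$ to $\mu-l\alpha_j$ with $l\geq c_j\om(\alpha_j,\mu)$. So it ends at an angle at least $T_j(\arg\mu)$. Since $0<a$, we get
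\begin{equation}\label{angle}
T_j\cdots T_1(0)<b\qquad\mbox{if $\alpha_1,\dots,\alpha_j$ are marked}.
\end{equation}

Suppose that $\phi_j\geq b$ for some $j$, and take the least such $j$. Then $\alpha_1,\dots,\alpha_{j-1}$ are marked, because $\phi_1>\phi_j-\pi\geq a-\pi$. After $i-1$ right mutations the first vector has angle $T_1^{-1}\cdots T_{i-1}^{-1}(\phi_i)$. By (\ref{angle}), this is strictly positive for $i=j$. So we resolve $n$ by stopping as soon as this angle is non-negative. The case when some $\phi_j\leq a-\pi$ is symmetric.

It remains to treat the case when all vectors are marked. Let $S=-T_1^{-1}\cdots T_r^{-1}$, where $-1$ is lifted to the rotation by $\pi$. Then $r$ right mutations apply $S$ to the configuration, and $r$ left mutations apply $S^{-1}$. Right mutations increase the angle of the first vector, and left mutations decrease the angle of the last one. Hence $S(\phi_1)>\phi_1$ and $S^{-1}(\phi_r)<\phi_r$. By (\ref{angle}), $S(0)>0$.

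Suppose that neither sequence resolves $n$. Then $S^k(\phi_1)$ and $S^{-k}(\phi_r)$ converge to fixed points $s_-$ and $s_+$ of $S$, and
\[
s_+-\pi<\phi_1<s_-<0<s_+.
\]
So $S\neq1$ is an element of ${\rm SL}_2(\R)$ with two eigenlines, that is, it is hyperbolic. Then $S(\phi)-\phi$ has opposite signs on $(s_+-\pi,s_-)$ and on $(s_-,s_+)$. But it is positive at both $\phi_1$ and $0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

We prove the following by induction on $D$, for all $n$ and $u$ as in the proposition.
\begin{quote}
$(*_D)$ There is a $c\geq0$ such that $f_u\equiv(1+z^n)^c$ modulo terms of degree $>D$, and $G$ is $(n,c)$-regular at $u$.
\end{quote}
This suffices, since $c$ is independent of $D$ for $D\geq|n|$, and charts preserve top forms. For $D=0$ take $c=0$.

Consider the ray $u+tn$, $t\geq0$. The function $\psi_G(u+tn)$ is convex, and its slope at $0$ is $k$. So $\om(n,\cdot)>0$ on the support of every top form $G_{u+tn}$. Work modulo terms of degree $>D$. For large $t$ the ray lies only in walls containing $n$. The wall function there is $1+z^n$ if $n$ is one of the $e_i$, and $1$ otherwise. So the claim holds for large $t$, with the identity as a chart.

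Now decrease $t$. Regularity persists by Lemma \ref{chart}ii). The wall function changes at finitely many points, and we must show that the claim survives the passage through such a point $u_0$.

The lattice $\Lambda=N_{u_0}$ is larger than $\Z n$. The kernel of $\om(n,\cdot)$ on $\Lambda$ lies in $N_u=\Z n$. So $\Lambda$ has rank two, and $\om$ is non-degenerate on it. Near $u_0$ the diagram is the product of $\Lambda^\perp$ and a collection of rays in $\Lambda_\R$. The rays $\R_{>0}\alpha$ with $\alpha\in N^+$ form a configuration $\alpha_1,\dots,\alpha_r$. Crossing them from the negative side to the positive one gives $E_1\cdots E_r$. Going around the other way must give the same transport. So the wall function on the ray $-\R_{>0}n$ is the outgoing function at $n$.

Let $\Phi$ be the Newton polygon of $G_{u_0}$, projected to $\Lambda_\R$ along $\Lambda^\perp$. Mark $\alpha_j$ if the maximum $h_j$ of $\om(\alpha_j,\cdot)$ on $\Phi$ is positive. Let $\alpha_j\neq n$ be marked. For a small general $\varepsilon>0$, the point $u_0+\varepsilon\alpha_j$ satisfies the hypotheses of the proposition for $\alpha_j$, with $k=h_j$. By $(*_{D-1})$ and Lemma \ref{chart}ii), the function on this ray is $(1+z^{\alpha_j})^{c_j}$ up to terms of degree $\geq D$, and $G$ is $(\alpha_j,c_j)$-regular at $u_0$. We may drop these terms, since they do not affect the outgoing function at $n$ in degrees $\leq D$. For $\alpha_j=n$, the same information is provided, through degree $D$, by the claim for larger $t$.

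For marked $\alpha_j$ the top form $G_{u_0}$ lies in $\cO(\alpha_j,c_j)$. So $\Phi$ satisfies the hypotheses of Lemma \ref{plane}. Now Lemma \ref{mut} gives the claim beyond $u_0$. \qed

\subsection{Proof of Theorem \ref{basis}}

Let $G\in U$ be non-zero and homogeneous. We claim that $\psi_G\circ\gamma$ is convex for every broken line $\gamma$. Consider a break at a point $u\in n^\perp$, with bend $jn$, and put $\kappa=|\om(n,\gamma')|$. Let $[\mu,\mu+ln]$ be the Newton segment of $G_u$, and $k=\om(n,\mu)$. The slope of $\psi_G\circ\gamma$ jumps by
\[
l\kappa-jk.
\]
This is non-negative if $k\leq0$. If $k>0$, then $l\geq k\deg f_u$ by Proposition \ref{key}, while $j\leq\kappa\deg f_u$, where the degree is taken in $z^n$. The claim follows.

Write $\mu_i=\om(f_i,\mu)$ for the exponent of $X_i$ in $z^\mu$, and let $b_i=\psi_G(f_i)$ be its maximum on the support of $G$. Fix a generic $u\in C^-$. Then $G_u$ is a multiple of a monomial $z^\mu$. If $z^n$ occurs in $F_i^-$, there is a broken line ending at $u$, with initial exponent $f_i$ and $\gamma'(0)=f_i+n$. Comparing the slopes of $\psi_G\circ\gamma$ at $0$ and at infinity, we get
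\[
\mu_i-\la\bar\mu,n\ra=\om(f_i+n,\mu)\leq b_i.
\]
So $\bar\mu\in\Omega$. Taking $G=\vt_m$ with $m\in\Theta$, we see that $\Theta\subset\Omega$. The inclusion $\Omega\cap M\subset\Theta$ is Lemma \ref{rec}.

For general $G$, Lemma \ref{rec} shows that $\vt_\mu$ is supported in the set
\[
\{\nu\in\mu+N~|~\nu_i\leq b_i\mbox{ for all }i,\quad\om(u,\nu)\leq\om(u,\mu)\}.
\]
This set is finite and contains the support of $G$. Subtracting a multiple of $\vt_\mu$ from $G$ keeps the support in this set and decreases $\psi_G(u)$. After finitely many steps we get $0$. Finally, theta functions are linearly independent, since their lowest terms are distinct. \qed

\section{The cone of regular theta functions}\label{s4}

We first describe the divisor $x_i=0$. Let $x_i'\in U$ be the mutated cluster variable. It equals $x_i^{-1}(1+X_i)$ times a monomial in the $x_j$, $j\neq i$. The ring
\begin{equation}\label{div}
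\cO(e_i,1)/(x_i)=\Bigl(\C[y^{\pm1},\,x_j^{\pm1}~(j\neq i)]/(1+X_i)\Bigr)[x_i']
\end{equation}
is a domain of transcendence degree $2|I|-1$. Since $x_i$ is invertible in $\cO(e_j,1)$ for $j\neq i$, the quotient $U/x_iU$ embeds in (\ref{div}).

\begin{theorem}\label{facet}
There is no non-zero $n_0\in N$ such that $\la\Theta,n_0\ra\geq0$ and the set $\Theta_0=\{m\in\Theta~|~\la m,n_0\ra=0\}$ spans a hyperplane in $M_\R$.
\end{theorem}

\begin{proof}
For $|I|=1$ we have $\Theta=M$, so let $|I|\geq2$. Suppose that $n_0$ exists. We may take it primitive. Choose $w$ in the relative interior of the cone spanned by $\Theta_0$, with $N_w=\Z n_0$. Let $\pi$ be the limit of the transports from $C^+$ to generic points tending to $w$ from the side $\om(\cdot,n_0)<0$. The limit exists in each degree.

We claim that $\om(\cdot,n_0)\geq0$ on the support of $\pi(G)$, for all $G\in U$. By Theorem \ref{basis} we may take $G=\vt_\mu$. Suppose that $\pi(\vt_\mu)$ contains $z^\nu$ with $\om(\nu,n_0)<0$. Choose $m\in\Theta_0$ very long, with direction very close to that of $w$, and put $\rho=m+\nu$. Then $z^\nu$ occurs in $\vt_{\mu,u}$ for generic $u$ near $\rho$, and $z^m$ always occurs in $\vt_{m,u}$. By T2), $\vt_\rho$ occurs in the Laurent polynomial $\vt_\mu\vt_m$. By positivity, $\bar\rho\in\Theta$. But $\la\bar\rho,n_0\ra<0$. This proves the claim.

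Hence, keeping in $\pi(G)$ only the terms with $\om(\cdot,n_0)=0$, we get a ring homomorphism ${\rm res}$ from $U$ to a domain. For $\bar\mu\in\Theta_0$, the lowest term of ${\rm res}(\vt_\mu)$ is $z^\mu$. So ${\rm res}(U)$ has transcendence degree at least $2|I|-1$.

Let $\xi_1,\dots,\xi_{2|I|}$ be the coefficients $y_j$ together with the variables of the initial cluster, or of an adjacent one. Let $\partial_a$ be a basis of invariant vector fields on the torus, with $\partial_1z^\nu=\om(\nu,n_0)z^\nu$. Mutations and wall-crossings preserve the logarithmic volume form up to sign. Therefore
\[
\det\bigl(\partial_a\pi(\xi_b)\bigr)={\rm const}\cdot\prod_b\pi(\xi_b),\qquad{\rm const}\neq0.
\]
The first row of this matrix has no terms with $\om(\cdot,n_0)=0$. So ${\rm res}(\prod\xi_b)=0$. The $y_j$ are invertible, so ${\rm res}$ kills a variable in each of these clusters.

Let ${\rm res}(x_i)=0$. The surjection of domains $U/x_iU\to{\rm res}(U)$ does not decrease the transcendence degree, so it is injective. But $x_i'$ and the $x_j$, $j\neq i$, are non-zero in (\ref{div}). So ${\rm res}$ kills no variable of the cluster mutated at $i$, a contradiction.
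\end{proof}

\begin{proposition}\label{V}
If $V\subset\Omega$, then $\Theta=M$.
\end{proposition}

\begin{proof}
Grade all rings by the class of $\bar\mu$ in $M_\R/V$, and put $s=\dim M_\R/V$. The degree zero part $U_0$ of $U$ contains $\vt_\mu$ for all $\bar\mu\in V\cap M$. So its transcendence degree is $2|I|-s$. The ring (\ref{div}) is graded, and the degrees of $x_i'$ and the $x_j$ span $M_\R/V$. So its degree zero part has transcendence degree at most $2|I|-1-s$.

Therefore some non-zero $G\in U_0$ is divisible by $x_i$ in $U$. Expanding $G/x_i$ by Theorem \ref{basis}, we find a point of $\Theta$ in $V-f_i$. Hence $-f_i\in\Omega$. This holds for all $i$, so $\Omega=M_\R$.
\end{proof}

\section{Algebraic DT-transformations are regular}\label{s5}

\subsection{Logarithmic derivatives and Puiseux expansions}

For $\xi\in M_\R$, let $\partial_\xi$ be the derivation $z^n\mapsto\la\xi,n\ra z^n$ of $\C[[X]]$.

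\begin{lemma}\label{log}
Let ${\mathfrak q}$ be a formal Poisson automorphism which multiplies each $z^\mu$ by a power series in $X$ with constant term $1$. Write ${\mathfrak q}(z^m)=z^mF$, where $m\in M$. If all $Y_j={\mathfrak q}(X_j)$ are algebraic, respectively rational, then so is $\partial_\xi F/F$ for every $\xi\in V$.
\end{lemma}

\begin{proof}
The identity $\{\log{\mathfrak q}(z^m),\log Y_j\}=\la m,e_j\ra$ reads
\[
\partial_m\log Y_j-\sum_i\partial_{p(e_i)}\log F\cdot\partial_{f_i}\log Y_j=\la m,e_j\ra.
\]
The matrix $(\partial_{f_i}\log Y_j)$ is invertible, since its constant term is the identity. Solve for the $\partial_{p(e_i)}\log F$.
\end{proof}

The next lemma is essentially due to McDonald \cite{McD} and Gonz\'alez P\'erez \cite{GP}; see also \cite{ADR}. For a cone $\sigma\subset M_\R$, denote by $\sigma^\vee\subset N_\R$ the dual cone.

\begin{lemma}\label{pui}
Given finitely many irreducible polynomials over $\C(X)$, there are an integer $k$ and a finite arrangement of rational hyperplanes in $M_\R$ with the following property. For each closed chamber $\sigma$, every polynomial has a full set of roots among the series with exponents in $\frac1kN$, and the non-zero roots have the form
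\[
a\,z^\lambda\bigl(1+\mbox{terms with exponents in }\sigma^\vee-\{0\}\bigr),\qquad a\in\C^*,\quad\lambda\in\pm\sigma^\vee.
\]
\end{lemma}

\begin{proof}
Discard the polynomial with root $0$, and clear denominators. Let $\Delta$ be the product of the discriminants and of the first and last coefficients. Choose an arrangement refining the normal fan of the Newton polytope of $\Delta$. When $v=-\log|X|$ lies in a suitable translate of $\sigma$, one monomial of $\Delta$ dominates. On this domain, after passing to the variables $X_j^{1/k}$, each root is holomorphic and nowhere zero. So it equals $z^\lambda e^S$ with $S$ holomorphic.

The usual bounds on the roots of a polynomial give ${\rm Re}\,S=O(1+|v|)$. Taking Fourier coefficients on the tori $|X|={\rm const}$, we see that the Laurent series of $S$ is supported in $\sigma^\vee$. Finally, add to the arrangement the hyperplanes orthogonal to the non-zero $\lambda$.
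\end{proof}

For $v\in M_\R$ with $\Q$-independent coordinates, let ${\mathbb K}_v$ be the field of series with exponents in $\frac1kN$ having, for each $t$, only finitely many terms with $\la v,\cdot\ra<t$. If $v\in\sigma$, it contains the roots listed in Lemma \ref{pui}.

\subsection{Proof of Theorem \ref{A}}

The implications d) $\Rightarrow$ b) $\Rightarrow$ a) and d) $\Rightarrow$ c) are clear. Condition c) says that $p(N)\subset\Theta$. So it implies d) by Theorem \ref{basis} and Proposition \ref{V}.

\paragraph{a) $\Rightarrow$ d).}
The series $\p(X_j)$ are algebraic over $\C(X)$ and algebraically independent. So the $X_j$ are algebraic over $\C(\p(X))$. Applying $\p^{-1}$, we see that the $\p^{-1}(X_j)$ are algebraic. Put $F=\prod F_i^-$. By positivity, $\Omega$ is the set of linear forms bounded below on the support of $F$. By Lemma \ref{log}, the series $r_\xi=\partial_\xi F/F$ are algebraic for $\xi\in V$. Apply Lemma \ref{pui} to their minimal polynomials, with $\xi$ running through a basis of $V$.

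Let $\sigma$ be a chamber meeting the interior of $\Omega$. Take $v\in\sigma\cap{\rm int}\,\Omega$ with $\Q$-independent coordinates. Then $F\in{\mathbb K}_v$. Write $F=az^ne^S$ in this field, where $v$ is positive on the support of $S$. Clearing denominators, we see that $\partial_\xi F/F=\la\xi,n\ra+\partial_\xi S$ satisfies in ${\mathbb K}_v$ the equation of $r_\xi$. So it is one of the roots from Lemma \ref{pui}. If it is non-zero, then $\la v,\lambda\ra\geq0$, so it is supported in $\sigma^\vee$.

Hence all exponents of $S$ outside $K$ lie in $\sigma^\vee$. Separating them from the others, we get
\[
F=z^n\,H\,h,\qquad\mbox{where $H^{\pm1}$ is supported in $\sigma^\vee$, and $h$ is supported in $K$}.
\]
So a point of $\sigma$ lies in $\Omega$ if and only if it is bounded below on the support of $h$. Since $V$ vanishes on $K$, we conclude that
\begin{equation}\label{loc}
w\in\Omega\cap\sigma,\quad w'\in\sigma,\quad w'-w\in V\qquad\Longrightarrow\qquad w'\in\Omega.
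\end{equation}

Suppose first that $V\subset\overline\Omega$. Each point of $V$ then lies in a chamber meeting ${\rm int}\,\Omega$. By (\ref{loc}) with $w=0$, we get $V\subset\Omega$. Proposition \ref{V} gives d).

Otherwise choose $\xi\in V$ outside $\overline\Omega$. For $w\in{\rm int}\,\Omega$, let $b(w)$ be the last point of the ray $w+\R_{\geq0}\xi$ in $\overline\Omega$. Some chamber $\sigma$ contains a final piece of the segment $[w,b(w)]$. By (\ref{loc}), $b(w)$ lies in $\Omega$ and is not interior to $\sigma$. The projection of the set of points $b(w)$ along $\xi$ is open. So one of our finitely many rational hyperplanes meets $\Omega\cap\partial\Omega$ in a set of positive measure in that hyperplane. Since $\Omega$ is convex, this hyperplane supports $\Omega$, and is spanned by the lattice points of $\Omega$ lying in it. This contradicts Theorems \ref{basis} and \ref{facet}.

\paragraph{The last assertion.}
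Assume d). The theta functions form bases by Theorem \ref{basis}. Also $\Omega=M_\R$, so the $F_i^-$ are polynomials. Changing the sign of $\om$ amounts to reversing the quiver, and exchanges $C^+$ with $C^-$. For the reversed quiver the cone of regular theta functions thus contains all $\pm f_i$. By Theorem \ref{basis}, the $\vt^-_\mu$, $\mu\in L$, form a basis of $\bigcap\cO(-e_i,1)=\Sigma(U)$. Since $\p(\vt_\mu^-)=\vt_\mu$, the map $\DT=\p\circ\Sigma$ is an automorphism of $U$. It reverses the $L/N$-grading, so it preserves $\cO(\cX)$. \qed

\section{DT-transformations of quivers with potentials}\label{s6}

Write $\DT^W=\p^W\circ\Sigma$. The formal automorphism $\p^W$ is Poisson: it is induced by the conjugation by the stack of all modules in the Hall algebra. See \cite{N,Br}, and \cite{Mou} for formal potentials. So Lemma \ref{log} applies to it. The next lemma uses the linear algebra of mutations from \cite{DWZ}.

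\begin{lemma}\label{quot}
The part of $F_i^W$ supported on a line $n+\Z e_j$ is a polynomial. If $k=\delta_{ij}+(e_j,n)>0$, it is divisible by $(1+X_j)^k$.
\end{lemma}

\begin{proof}
Fix the quotient spaces $E_l$ of a quotient $E$ of $P_i$ at all vertices $l\neq j$. Put $E_{\rm in}=\bigoplus_{l\to j}E_l$ and $E_{\rm out}=\bigoplus_{j\to l}E_l$. The second derivatives of $W$ define a map $\gamma:E_{\rm out}\to E_{\rm in}$.

By the relations ending at $j$, the largest possible quotient $E_j$ is $\C^{\delta_{ij}}\oplus{\rm coker}\,\gamma$. The smallest one is its image in $E_{\rm out}$. By the relations starting at $j$, this image lies in $\ker\gamma$. All intermediate quotients occur. The difference $s$ of the two extreme dimensions is at least $\delta_{ij}+\dim E_{\rm in}-\dim E_{\rm out}=k$. The intermediate quotients form Grassmannians, which together contribute a monomial times $(1+X_j)^s$. Integrate over the fixed data with respect to the Euler characteristic.
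\end{proof}

\paragraph{Proof of Theorem \ref{B}.}
Isolated vertices split off, so we assume that there are none. Put $F=\prod F_i^W$ and $m=-\sum f_i$. By Lemma \ref{log}, $\partial_\xi F/F\in\Q(X)$ for $\xi\in V\cap M$.

\emph{1. For some $k>0$ one has $F^k=Hh$, where $H$ and $h$ are power series with constant term $1$, $H$ is rational, and $h$ is supported in $K$.}

We use the classical argument for first order equations with vanishing $p$-curvature, cf.\ \cite{H}. Choose a basis of $N$ containing a basis of $K$. Let $t$ be the monomial of a basis vector outside $K$. Regard $r=(\partial F/\partial t)/F$ as a rational function of $t$ over the field of the remaining variables. Since $F$ has integer coefficients, Jacobson's formula gives, for almost all primes $\ell$,
\[
r^\ell+(\partial/\partial t)^{\ell-1}r\equiv F^{-1}(\partial/\partial t)^\ell F\equiv0\pmod\ell.
\]
Expand $r$ in partial fractions. The congruence shows that $r$ has no polynomial part and only simple poles, and that each residue satisfies $c^\ell\equiv c$ for almost all $\ell$. So the residues are constants, and they are rational by Kronecker's theorem. Thus a power of $F$, divided by a rational function, does not depend on $t$.

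Repeat this for the other basis vectors outside $K$. We get $k>0$, $n\in N$, distinct irreducible polynomials $H_s$ and non-zero integers $c_s$ such that
\[
k\,\partial_\xi\log F=\la\xi,n\ra+\sum_sc_s\,\partial_\xi\log H_s,\qquad\xi\in V.
\]
Absorb into the first term those $H_s$ which are supported in a coset of $K$. Each remaining $H_s$ is a pole of the left side for some $\xi$. The left side is a power series, so $H_s(0)\neq0$, and we normalize $H_s(0)=1$. Comparing constant terms gives $\la\xi,n\ra=0$. Put $H=\prod H_s^{c_s}$.

\emph{2. Write $H=G/P$, where $G$ and $P$ are coprime polynomials with constant term $1$. Then $z^{km}G\in U$.}

Fix $j$, and put
\[
E=E_{e_j,1}^{-1},\qquad R=\C[X_j^{\pm1}][X_l~(l\neq j)],\qquad\widehat R=\C[X_j^{\pm1}][[X_l~(l\neq j)]].
\]
Since $e_j\notin K$, the series $h^{-1}$ lies in $\widehat R$. It is fixed by $E$. By Lemma \ref{quot}, $H\in\widehat R$ and $E(z^{km}H)=z^{km}H'$ with $H'\in\widehat R$.

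If a ratio of coprime elements of $R$ lies in $\widehat R$, then its denominator has no zeros on the punctured $X_j$-axis. This follows from the faithful flatness of the completion of the local ring at each point of that axis. It applies to $P$.

Write $E(P)=(1+X_j)^bP'$, where $P'\in R$ is not divisible by $1+X_j$. Then $H'P'$ equals $E(G)$ times a power of $1+X_j$, and lies in $\widehat R$. So it lies in $R$. It is coprime to $P'$, since $E$ is an automorphism of $R[(1+X_j)^{-1}]$. Hence $P'$ also has no zeros on the punctured axis. On this axis $E(P)=P$, so $b=0$. Therefore $E(z^{km}G)=z^{km}H'P'$ is a Laurent polynomial. This means that $z^{km}G\in\cO(e_j,1)$.

\emph{3.} The lowest term of $z^{km}G$ is $z^{km}$. By Theorem \ref{basis}, $km\in\Omega$. Since $\Omega$ is a convex cone containing all $f_i$, it is the whole space. \qed

\section{A regular canonical basis with a transcendental $\DT^W$}\label{s7}

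Let $Q$ have the arrows $a,b:1\to2$, $c_i:2\to3$ and $d_i:3\to1$, where $i=1,\dots,4$. We compose paths from right to left.

\subsection{The theta functions are regular}

We have $X_1=y_1x_2^{-2}x_3^4$, $X_2=y_2x_1^2x_3^{-4}$ and $X_3=y_3x_1^{-4}x_2^4$. A direct check shows that $U$ contains
\[
x_2^{-1}x_3^4(1+X_2),\qquad w=x_1^{-1}x_2(1+X_1+X_1X_2).
\]
Define $\xi_l\in U$ by $\xi_0=x_1$, $\xi_1=x_2$ and $\xi_{l+1}=w\xi_l-y_1y_2\xi_{l-1}$. By induction, $\xi_l$ is $x_1(x_2/x_1)^l$ times a polynomial in $X$ with constant term $1$. It is also a polynomial in $x_3$, congruent to $x_1(x_2/x_1)^l$ modulo $x_3^4$. Therefore
\[
\sum_{l=0}^4\binom4l\,y_3^l\,\xi_{4l}\equiv x_1(1+X_3)^4\pmod{x_3^4},
\]
and the left side divided by $x_3^4$ lies in $U$.

Taking the lowest terms of these three elements, we see from Theorem \ref{basis} that $\Theta$ contains $(0,-1,4)$, $(-1,1,0)$ and $(1,0,-4)$. These vectors span a rational plane and add up to zero. So $\Omega$ contains a closed rational half-space. By Theorem \ref{facet}, $\Theta=M$.

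\subsection{A special potential}

Let $\cQ(W)$ be the set of dimension vectors of the finite dimensional nilpotent quotients of $P_3$. Let $\cQ_0(W)$ be its subset where $n_1=n_2$. For distinct $\lambda_1,\dots,\lambda_4\in\C$ put
\[
W_0=\sum_ic_i(a-\lambda_ib)d_i+\tfrac12\Phi^2,\qquad\Phi=\sum_ic_ibd_i.
\]
This choice leads to a central extension, in the sense of \cite{ER}, of the preprojective algebra $\Pi$ of affine type ${\rm D}_4$.

\begin{lemma}\label{W0}
One has $n_1\geq n_2$ on $\cQ(W_0)$. The set $\cQ_0(W_0)$ does not depend on the $\lambda_i$. On this set $n_1-2n_3$ is unbounded above, and $|n_1-2n_3|=O(|n|^{3/4})$.
\end{lemma}

\begin{proof}
The derivatives of $W_0$ with respect to $c_i$, $d_i$ and $a$ give the relations
\[
(a-\lambda_ib)d_i=-bd_i\Phi,\qquad c_i(a-\lambda_ib)=-\Phi c_ib,\qquad\sum_id_ic_i=0.
\]
Let $E$ be a quotient of $P_3$. Then $E_1=\sum d_iE_3$, so $E_2=bE_1$ and $n_1\geq n_2$.

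Suppose that $n_1=n_2$, and identify $E_1$ with $E_2$ by $b$. The operator $\Phi$ is nilpotent. So $E_1$ is the direct sum of the generalized eigenspaces $V_i=d_iE_3$ of $a$, with eigenvalues $\lambda_i$, and $c_i$ vanishes on $V_j$ for $j\neq i$. Let $u_i$ be the restriction of $a-\lambda_i$ to $V_i$. The relations become
\begin{equation}\label{star}
d_ic_i=0,\qquad u_id_i=-d_i\Phi,\qquad c_iu_i=-\Phi c_i,\qquad\mbox{where }\Phi=\sum_ic_id_i.
\end{equation}
The remaining relation, the derivative with respect to $b$, follows from these. Conversely, a nilpotent solution of (\ref{star}) generated by a vector in $E_3$ is a quotient of $P_3$. The $\lambda_i$ do not appear in (\ref{star}).

The operators $\Phi$ and $-u_i$ form a nilpotent endomorphism $\zeta$ of $E$. The solutions with $\zeta=0$ are the nilpotent $\Pi$-modules generated by one vector at the central vertex. Recall that $\Pi$ is Morita equivalent to the skew group algebra of the quaternion group acting on $\C^2$. So the central projective $\Pi$-module has dimension $2l+1$ at the center in degree $2l$, and dimension $l+1$ at each leg in degree $2l+1$. Its truncations have $n_3=j^2$ and $n_1=2j(j+1)$. Hence $n_1-2n_3$ is unbounded above.

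If $\zeta=0$, the corresponding quiver variety is non-empty, so its dimension is non-negative. By \cite[Corollary 3.12]{Nak}, this dimension is $2n_3-2\sum_i(\dim V_i-n_3/2)^2$. Therefore
\begin{equation}\label{nak}
|n_1-2n_3|\leq2\sqrt{n_3}.
\end{equation}

In general (\ref{nak}) applies to each layer $\zeta^jE/\zeta^{j+1}E$. The dimensions of the non-zero layers strictly decrease. Indeed, $\zeta$ maps each layer onto the next. If two consecutive layers had the same dimension, all spaces of $\zeta^jE/\zeta^{j+2}E$ would be free over $\C[\zeta]/\zeta^2$. Taking traces over this ring, we would get ${\rm tr}\,\Phi=\sum{\rm tr}\,d_ic_i=0$. But ${\rm tr}\,\Phi$ is $\zeta$ times the rank at the center. So this rank is zero, and the layers vanish.

Thus there are $O(|n|^{1/2})$ layers. Adding the inequalities (\ref{nak}) and using the Cauchy--Schwarz inequality, we get the last claim.
\end{proof}

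For an irrational $\varepsilon>0$ put $v_\varepsilon(n)=(2+\varepsilon)n_3-n_1$. By Lemma \ref{W0}, $v_\varepsilon$ tends to $+\infty$ on $\cQ_0(W_0)$. It has a unique minimum point $n(\varepsilon)$ there, which is an extreme point of the convex hull of $\cQ(W_0)$. Moreover,
\begin{equation}\label{unb}
n_1(\varepsilon)-2n_3(\varepsilon)\longrightarrow\infty\qquad\mbox{as }\varepsilon\to0.
\end{equation}

\subsection{Proof of Theorem \ref{C}}

We use two general facts.

First, \emph{if $n$ is an extreme point of the convex hull of $\cQ(W)$, then ${\rm Quot}_n(P_3)$ is one reduced point}. Indeed, let $P_3/J$ and $P_3/J'$ be two of its points. A non-zero map $J\to P_3/J'$ with image of dimension vector $n'$ produces quotients of dimension vectors $n\pm n'$. So ${\rm Hom}(J,P_3/J')=0$. This gives $J=J'$, and shows that the tangent space vanishes.

Second, \emph{the condition $n\in\cQ(W)$ involves finitely many coefficients of $W$, and is Zariski closed}. Indeed, let ${\rm Hilb}_n$ be the smooth variety of representations of $Q$ of dimension vector $n$ with a generating vector at the vertex $3$. Then ${\rm Quot}_n(P_3)$ is cut out of its nilpotent locus by the derivatives of $W$. This locus is projective, and long paths vanish on it.

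\begin{lemma}\label{pers}
The vector $n(\varepsilon)$ belongs to $\cQ(W)$ for every potential $W$.
\end{lemma}

\begin{proof}
A general pencil of $4\times4$ matrices can be diagonalized. So, by closedness, it suffices to treat $W=W_0+W'$, where $W'$ is a combination, with small coefficients, of a fixed finite set of cycles of length $\geq6$. Let $E$ be the quotient of dimension vector $n=n(\varepsilon)$ for $W_0$. Since the space ${\rm Hom}(J,E)$ above vanishes, $E$ is a non-degenerate critical point of ${\rm tr}\,W_0$ on ${\rm Hilb}_n$. So ${\rm tr}\,W$ has a critical point nearby. We must show that it is nilpotent.

Near $E$ we set $b=1$ and decompose the space at the vertex $1$ into spectral subspaces $V_i$, on which $a=\lambda_i+u_i$. This identifies ${\rm Hilb}_n$, locally, with the similar variety for the quiver with vertices $V_i$, $E_3$ and arrows
\[
u_i:V_i\to V_i,\qquad c_{ji}:V_i\to E_3,\qquad d_{ij}:E_3\to V_i,
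\]
where $c_{ji}$ and $d_{ij}$ are the components of $c_j$ and $d_j$. Let $\C^*$ act on the latter variety, with weight $1$ on $c_{ii},d_{ii}$ and weight $2$ on all other arrows. The relations (\ref{star}) are homogeneous and $E$ is unique, so $E$ is a fixed point. All terms of ${\rm tr}\,W$ have weight $\geq4$. So the function
\[
g_t(\,\cdot\,)=t^{-4}\,({\rm tr}\,W)(t\,\cdot\,)
\]
is polynomial in $t$.

For $W=W_0$, the point $E$ is a non-degenerate critical point of $g_t$ for all $t$. For $t\neq0$ this is clear. For $t=0$, note that $g_t$ is even in the arrows with $i\neq j$, and that its restriction to the locus where they vanish does not depend on $t$. These arrows enter $g_0$ only through the non-degenerate form $\sum_{i\neq j}(\lambda_i-\lambda_j)\,{\rm tr}\,c_{ji}d_{ij}$.

So for small $W'$ and $|t|\leq1$, the function $g_t$ has a unique critical point $E_t$ near $E$, and it is holomorphic in $t$. By uniqueness, $t\cdot E_t=E_1$ for $|t|=1$. Let $\tau$ be the trace of a cycle of weight $k>0$ in the new quiver. Then $t^k\tau(E_t)=\tau(E_1)$ on the circle, hence on the disc. Setting $t=0$, we get $\tau(E_1)=0$. So $E_1$ is nilpotent as a representation of the new quiver, and therefore as a representation of $Q$.
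\end{proof}

Now let $W$ be very general: it avoids those of the countably many closed sets $\{W~|~n\in\cQ(W)\}$ which are proper. Then $\cQ(W)\subset\cQ(W_0)$. By Lemma \ref{pers}, each $n(\varepsilon)$ is an extreme point of the convex hull of $\cQ(W)$. So it occurs in $F_3^W$ with coefficient $1$.

Suppose that $\DT^W$ is algebraic. Put $\xi=p(e_1)=(0,-2,4)$. By Lemma \ref{log}, $\partial_\xi F_3^W/F_3^W$ is algebraic. Let $F^0$ be the part of $F^W_3$ with $n_1=n_2$. It is a series in the two variables $X_1X_2$ and $X_3$. Since $n_1\geq n_2$ on the support of $F^W_3$, taking the part of lowest degree in $n_1-n_2$ of an algebraic equation shows that $r=\partial_\xi F^0/F^0$ is algebraic.

The series $F^0$ lies in the field ${\mathbb K}_{v_\varepsilon}$ in these two variables, and its leading term there is $z^{n(\varepsilon)}$. So, for small $\varepsilon$, the leading term of $r$ in this field is the constant
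\[
\la\xi,n(\varepsilon)\ra=-2\bigl(n_1(\varepsilon)-2n_3(\varepsilon)\bigr).
\]
By Lemma \ref{pui}, only finitely many leading terms can occur. This contradicts (\ref{unb}). \qed

\end{document}
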